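# Closed Hyperbolic Manifolds with Finite First Homology

Claude

*Autonomous unpublished manuscript*

## Section 0. Introduction.

The first Betti number $b_1$ is among the simplest invariants of a closed manifold, and for hyperbolic manifolds it has been studied mostly in one direction. Millson [Mi] found closed hyperbolic manifolds with $b_1>0$ in every dimension, by showing that an arithmetic manifold of simplest type has a congruence cover with a nonseparating totally geodesic hypersurface. Agol [Ag] proved that every closed hyperbolic 3-manifold has a finite cover with $b_1>0$. The opposite direction is much less understood. In high dimensions hyperbolic manifolds are usually obtained from orbifolds by passing to a deep cover, in order to remove the torsion, and this same step tends to create homology.

Here is what was known about closed hyperbolic manifolds with $b_1=0$. In dimension three they are plentiful. Cooper asked whether they can have arbitrarily large injectivity radius ([Ki], Problem 3.58). Calegari and Dunfield [CD] showed that they can, assuming some conjectures in number theory, and Boston and Ellenberg [BE] removed the assumptions. In dimensions four and five there are explicit manifolds built from Coxeter polytopes whose Betti numbers can be found by computer (see [MZ], [Ch]). In dimension seven Bergeron and Clozel [BC] proved that $b_1=0$ for the congruence manifolds coming from triality. To our knowledge the literature contains no closed orientable example in any dimension $n\geq 6$ other than 7. We show that there are examples in all of these dimensions, and that the analogue of Cooper's question has a positive answer.

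**Main Theorem.** *Let $n\geq 5$ and $R>0$. There is a closed orientable hyperbolic $n$-manifold $M$ such that:*

*(i) $b_1(M)=0$, that is, $H_1(M;\mathbb Z)$ is finite.*

*(ii) The injectivity radius of $M$ is larger than $R$.*

*(iii) $H^1(\pi_1M;\mathfrak{sl}_{n+1}(\mathbb R))=0$, where $\pi_1M$ acts through its holonomy in $O(n,1)$.*

**Addendum to Main Theorem.** *If $n\geq 6$, then $M$ can be chosen commensurable to any given closed arithmetic hyperbolic $n$-manifold of simplest type.*

The term "simplest type" is recalled in 1.1. In even dimensions every arithmetic hyperbolic manifold is of this type, so we get the following counterpart to Millson's theorem.

**Corollary 1.** *Every closed arithmetic hyperbolic manifold of even dimension $n\geq 6$ is commensurable to infinitely many closed orientable hyperbolic manifolds with $b_1=0$.*

The field of definition is a commensurability invariant. By varying it we obtain the next corollary.

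**Corollary 2.** *For each $n\geq 6$, the closed orientable hyperbolic $n$-manifolds with $b_1=0$ fall into infinitely many commensurability classes.*

Item (iii) concerns real projective structures. Johnson and Millson [JM] showed that the projective structure of a closed hyperbolic manifold can be bent along any embedded two-sided totally geodesic hypersurface. Rigid examples are known in dimension three [CLT], [HP].

**Corollary 3.** *In every dimension $n\geq5$ there are closed orientable hyperbolic manifolds, of arbitrarily large injectivity radius, whose real projective structure is locally rigid.*

**Proof.** By (iii) and Weil's criterion [W2], every representation $\pi_1M\to PGL_{n+1}(\mathbb R)$ close to the holonomy is conjugate to it. Now apply the Ehresmann–Thurston principle.

If we do not insist on orientability in even dimensions, we can say more.

**Theorem A.** *Let $n\geq 4$. There is a prime $p$ and a tower $M_1\leftarrow M_2\leftarrow\cdots$ of closed hyperbolic $n$-manifolds, each a regular cover of $M_1$ of $p$-power degree, with injectivity radii tending to infinity, such that*
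$$b_k(M_j)=0\quad\text{for all } j \text{ and all odd } k<n/3.$$
*Each $M_j$ satisfies (iii) of the Main Theorem, and is orientable if and only if $n$ is odd.*

**Remarks.**

**1.** We use one deep result: the theorem of Bergeron, Millson and Moeglin [BMM] that the low degree cohomology of a congruence manifold is spanned by totally geodesic cycles (see 1.2). Its proof rests on Arthur's endoscopic classification [Ar], hence on the stabilization of the twisted trace formula [MW] and the forms of the fundamental lemma assumed there. Our vanishing statements inherit this dependence. Everything else we use is classical.

**2.** Our method does not give orientable examples in dimension four (see 0.3), and it says nothing about Betti numbers of even degree.

Before the proofs we describe the construction informally.

**0.1. One-sided hypersurfaces.** The closed totally geodesic hypersurfaces of an arithmetic manifold $\Gamma\backslash\mathbb H^n$ of simplest type come from hyperplanes $x^\perp$, where $x$ is a rational vector. If some $\gamma\in\Gamma$ sends $x$ to $-x$, the hypersurface is one-sided and carries no real cohomology class. In view of [BMM] it is enough to find a torsion-free congruence lattice in which this happens for *every* positive rational vector $x$.

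Cancellation between $x$ and $-x$ is familiar from the theory of special cycles, where congruence conditions are imposed to prevent it (see [KM]). We need it for each connected hypersurface separately. Strong approximation turns this into one problem at each prime, together with a compatibility condition on spinor norms.

**0.2. Odd dimensions.** When $n$ is odd the matrix $-1$ has determinant one. It does not belong to $\Gamma$, because it exchanges the two sheets of the hyperboloid. But we can take for $\Gamma$ the matrices congruent to $\pm1$ modulo one suitable prime, and impose as little as possible at the other primes. This group is torsion-free, and the freedom at the other primes takes care of the spinor norms.

**0.3. Even dimensions.** When $n$ is even, $-1$ has determinant $-1$, and the construction above gives nonorientable manifolds. So we must negate every vector by a rotation. At an odd prime, a compact group that does this always contains involutions.

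We therefore use two primes. At each of them we choose a $\mathfrak p$-adic norm for which every vector has its leading term in exactly one of a few blocks. It is then enough to negate one block at a time, and a small finite group can do that. At the first prime this is the Klein four-group, and its involutions have $(-1)$-eigenspaces of dimension $2$ or $n$. At the second it is the quaternion group, and its only involution has a $(-1)$-eigenspace of dimension $4$. For $n\geq 6$ no rational involution fits both.

The paper is organized as follows. In Section 1 we reduce the vanishing statements to the existence of elements that negate subspaces. In Section 2 we make this a local question. The local groups are constructed in Sections 3 and 4. The Main Theorem is proved in Section 5, and Theorem A in Section 6.

## Section 1. Arithmetic Manifolds and Geodesic Cycles.

**1.1. Congruence lattices.** Throughout, $n\geq 4$ and $m=n+1$. Let $F\subset\mathbb R$ be a totally real number field, $F\neq\mathbb Q$, with ring of integers $\mathcal O$. Let
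$$q(x)=c_1x_1^2+\dots+c_mx_m^2,\qquad c_i\in\mathcal O,$$
be a form on $V=F^m$. We assume that $q$ has signature $(n,1)$ over $\mathbb R$, and is positive definite under every other embedding of $F$. Write
$$L=\mathcal O^m,\qquad d=c_1\cdots c_m,\qquad B(x,y)=q(x+y)-q(x)-q(y).$$
One example will have a special role:

**(1.1.1.)** $\qquad F=\mathbb Q(\sqrt5),\qquad q=x_1^2+\dots+x_n^2-\tfrac{1+\sqrt5}{2}\,x_{n+1}^2 .$

In this example $d$ is a unit.

Hyperbolic space $\mathbb H^n$ is one sheet of $\{q=-1\}\subset V_{\mathbb R}$. Its isometry group is the subgroup $O^+\subset O(V_{\mathbb R})$ that preserves this sheet. An element of $O^+$ preserves orientation if and only if it has determinant 1. The group $O(L)\cap O^+$ is a cocompact lattice. A closed hyperbolic $n$-manifold is *arithmetic of simplest type* if its group is, up to conjugacy, commensurable to such a lattice.

For a finite prime $\mathfrak p$ of $F$ we write $F_{\mathfrak p}$, $\mathcal O_{\mathfrak p}$, $V_{\mathfrak p}$, $L_{\mathfrak p}$ for the completions. We call $\mathfrak p$ *good* if it does not divide $2d$. A *level* is a family $K=(K_{\mathfrak p})$ of compact open subgroups $K_{\mathfrak p}\subset O(V_{\mathfrak p})$, with $K_{\mathfrak p}=O(L_{\mathfrak p})$ for all but finitely many $\mathfrak p$. Put
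$$\Gamma(K)=\{\gamma\in O(V)\cap O^+ :\ \gamma\in K_{\mathfrak p}\text{ for all }\mathfrak p\}.$$
This group contains a principal congruence subgroup of $SO(L)\cap O^+$ with finite index. Hence it is a cocompact lattice commensurable to $O(L)\cap O^+$. It need not be contained in $O(L)$.

**1.2. Geodesic cycles.** Let $\mathcal S$ be the space of traceless self-adjoint endomorphisms of $V_{\mathbb R}$. As a representation of $O^+$ it is the space of harmonic quadratic polynomials, and
$$\mathfrak{sl}_{n+1}(\mathbb R)=\mathfrak{so}(n,1)\oplus\mathcal S .$$
Let $E$ be $\mathbb R$ or $\mathcal S$. Let $\Gamma'$ be a torsion-free congruence subgroup of $SO(L)\cap O^+$, and let $M'=\Gamma'\backslash\mathbb H^n$.

A positive definite subspace $U\subset V_{\mathbb R}$ of dimension $k$ gives a totally geodesic subspace $\mathbb H_U=\mathbb H^n\cap U^\perp$ of codimension $k$. Suppose that a subgroup $\Delta\subset\Gamma'$ preserves $\mathbb H_U$ and its orientation, that $\Sigma=\Delta\backslash\mathbb H_U$ is compact, and that $s\in E$ is fixed by $\Delta$. The image of $[\Sigma]\otimes s$ in $H_{n-k}(M';E)$ is called a *geodesic cycle*.

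**Theorem 1.2.1** (Bergeron–Millson–Moeglin; see [BMM], Section 1). *With the notation above:*

*(a) If $k<n/3$, then $H_{n-k}(M';\mathbb R)$ is spanned by geodesic cycles.*

*(b) For $n\geq4$, the space $H_{n-1}(M';\mathcal S)$ is spanned by geodesic cycles.*

The cycles used in [BMM] come from subspaces defined over $F$. In our range this is automatic.

**Lemma 1.2.2.** *If $k<n/3$, the subspace $U$ of a geodesic cycle is defined over $F$.*

**Proof.** Let $W$ be the complexification of $U^\perp$. By the Borel density theorem $W$ is an irreducible $\Delta$-module, and $\dim W>m/2$. The matrices of $\Delta$ have entries in $F$. So for $\sigma\in\mathrm{Aut}(\mathbb C/F)$ the space $\sigma W$ is $\Delta$-invariant. It has the same dimension as $W$, hence meets $W$ nontrivially, hence equals $W$. Therefore $U^\perp$ and $U$ are defined over $F$. ∎

**1.3. Reversed subspaces.** We say that a subspace $U\subset V$ is *positive* if $q$ is positive definite on $U_{\mathbb R}$. A linear map *reverses* $U$ if its restriction to $U$ is $-\mathrm{id}$. A group reverses $U$ if one of its elements does.

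**Proposition 1.3.1.** *Let $\Gamma=\Gamma(K)$ be torsion-free, and let $M=\Gamma\backslash\mathbb H^n$. Let $k<n/3$ be odd, and suppose that $\Gamma$ reverses every positive $k$-dimensional subspace of $V$. Then $b_k(M)=0$. If $k=1$, then also $H^1(\Gamma;\mathfrak{sl}_{n+1}(\mathbb R))=0$.*

**Proof.** Let $E=\mathbb R$, or let $k=1$ and $E=\mathcal S$. We show that $H^k(M;E)=0$. This is enough, because $H^1(\Gamma;\mathfrak{so}(n,1))=0$ by Calabi–Weil rigidity [W1].

The orientation character of $M$ is $\det$. So Poincaré duality gives
$$H^k(M;E)\cong H_{n-k}(M;E\otimes\det).$$
Choose a finite index subgroup $\Gamma'\subset\Gamma$ as in 1.2. By the transfer, $H_{n-k}(M';E)\to H_{n-k}(M;E\otimes\det)$ is onto. By 1.2.1 it remains to see that each geodesic cycle $[\Sigma]\otimes s$ maps to zero.

Let $U$ be the subspace of the cycle, and let $\Gamma_U$ be its stabilizer in $\Gamma$. The map $\Sigma\to M$ factors through the closed connected $(n-k)$-manifold $\Sigma_0=\Gamma_U\backslash\mathbb H_U$. The orientation character of $\Sigma_0$ is $\gamma\mapsto\det(\gamma|_{U^\perp})$. Writing $\det_U(\gamma)=\det(\gamma|_U)$, we get
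$$H_{n-k}(\Sigma_0;E\otimes\det)\cong (E\otimes{\det}_U)^{\Gamma_U}. \tag{1}$$
By 1.2.2 and the hypothesis, some $\gamma\in\Gamma$ reverses $U$. Then $\gamma\in\Gamma_U$, and $\det_U(\gamma)=(-1)^k=-1$. Hence (1) vanishes for $E=\mathbb R$.

Now let $k=1$ and $E=\mathcal S$. An element of (1) is an endomorphism $T$ that commutes with the kernel of $\det_U$. This kernel acts trivially on the line $U$. By Borel density it acts absolutely irreducibly on $U^\perp$. So $T$ is a scalar on $U$ and a scalar on $U^\perp$, and therefore $\gamma T\gamma^{-1}=T$. But invariance in (1) says $\gamma T\gamma^{-1}=-T$. Thus $T=0$. ∎

## Section 2. From Local to Global Reversal.

**2.1. Spinor norms.** For $q(w)\neq0$ let
$$r_w(v)=v-\frac{B(v,w)}{q(w)}\,w$$
be the reflection in $w$. Over a field $F'\supset F$, the *spinor norm* is the homomorphism $\theta:O(V_{F'})\to F'^{\times}/F'^{\times2}$ with $\theta(r_w)=q(w)$. Equalities between spinor norms are understood modulo squares. We have $\theta(-1)=d$. Over $\mathbb R$, an element lies in $O^+$ if and only if its spinor norm is positive.

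For a quadratic space $W$, let $O'(W)$ be the group of isometries with determinant 1 and spinor norm 1. We will use the strong approximation theorem of Eichler and Kneser in the following form ([OM], 104:4).

**(2.1.1.)** *Let $W$ be a nondegenerate quadratic space over $F$ of dimension at least 3 that is indefinite at some real place. Let $\Lambda\subset W$ be a lattice, let $T$ be a finite set of primes, and let $h_{\mathfrak p}\in O'(W_{\mathfrak p})$ for $\mathfrak p\in T$. Then there is $h\in O'(W)$ that is as close as we wish to $h_{\mathfrak p}$ for each $\mathfrak p\in T$, and that preserves $\Lambda_{\mathfrak p}$ for each $\mathfrak p\notin T$.*

**2.2. The criterion.**

**Proposition 2.2.1.** *Let $K$ be a level and let $U\subset V$ be positive, of dimension $k<n/3$. Let $\delta=\pm1$ and let $a\in F$ be totally positive. Suppose that for every $\mathfrak p$ some $g_{\mathfrak p}\in K_{\mathfrak p}$ reverses $U_{\mathfrak p}$ and satisfies*
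$$\det g_{\mathfrak p}=\delta,\qquad\theta(g_{\mathfrak p})=a .$$
*Then $U$ is reversed by an element of $\Gamma(K)$ of determinant $\delta$.*

**Proof.** Let $W=U^\perp$. It has dimension at least 4. It is indefinite over $\mathbb R$ and positive definite at the other real places. A nondegenerate form of dimension at least 4 over $F_{\mathfrak p}$ represents every element. So, by the Hasse–Minkowski theorem, $W$ represents every totally positive element of $F$.

The spinor norm of $(-\mathrm{id}_U)\oplus\mathrm{id}_W$ is the discriminant of $U$, which is totally positive. Multiplying this map by one or two reflections in suitable vectors of $W$, we obtain $\gamma_0\in O(V)$ that reverses $U$, with $\det\gamma_0=\delta$ and $\theta(\gamma_0)=a$.

The element $h_{\mathfrak p}=\gamma_0^{-1}g_{\mathfrak p}$ is the identity on $U_{\mathfrak p}$, and has determinant 1 and spinor norm 1. So it lies in $O'(W_{\mathfrak p})$. Choose a finite set $T$ such that for $\mathfrak p\notin T$ we have
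$$K_{\mathfrak p}=O(L_{\mathfrak p}),\qquad\gamma_0\in K_{\mathfrak p},\qquad L_{\mathfrak p}=(L\cap U)_{\mathfrak p}\oplus(L\cap W)_{\mathfrak p}.$$
Apply (2.1.1) with $\Lambda=L\cap W$, extend $h$ by the identity on $U$, and put $\gamma=\gamma_0h$.

For $\mathfrak p\in T$ we have $\gamma\in K_{\mathfrak p}$, because $K_{\mathfrak p}$ is open and $\gamma$ is close to $g_{\mathfrak p}$. For $\mathfrak p\notin T$ both $\gamma_0$ and $h$ lie in $K_{\mathfrak p}$. Finally $\theta(\gamma)=a>0$, so $\gamma\in O^+$. Hence $\gamma\in\Gamma(K)$. It reverses $U$ and has determinant $\delta$. ∎

## Section 3. Large Local Groups.

At all but one or two primes we want $K_{\mathfrak p}$ to be so large that the condition in 2.2.1 involves only the valuation of $a$. Here is the precise requirement.

A *$k$-background* for $q$ is a level $K^0$, together with a totally positive $a_0\in\mathcal O$, with the following property.

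**(3.0.1.)** *For every prime $\mathfrak p$, every subspace $U\subset V_{\mathfrak p}$ of dimension at most $k$, every $\delta=\pm1$ and every $u\in\mathcal O_{\mathfrak p}^\times$, some $g\in K^0_{\mathfrak p}$ reverses $U$ and has $\det g=\delta$ and $\theta(g)=a_0u$.*

**3.1. Split lattices.** For $\lambda\in F_{\mathfrak p}^\times$, let $P_r(\lambda)$ be the $\mathcal O_{\mathfrak p}$-lattice with basis $e_1,f_1,\dots,e_r,f_r$ and
$$q\Big(\sum (x_ie_i+y_if_i)\Big)=\lambda\sum x_iy_i .$$
Suppose that $P_r(\lambda)$ is an orthogonal summand of a lattice $\Lambda$, and that $w\in P_r(\lambda)$ has $q(w)\in\lambda\mathcal O_{\mathfrak p}^\times$. Then $B(\Lambda,w)\subset q(w)\mathcal O_{\mathfrak p}$, so $r_w\in O(\Lambda)$. This holds at dyadic primes too.

**Lemma 3.1.1.** *Given at most $r-1$ linear forms on $P_r(\lambda)\otimes F_{\mathfrak p}$ and a unit $u$, there is $w\in P_r(\lambda)$ in their common kernel with $q(w)=\lambda u$.*

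**Proof.** We may take $\lambda=1$. If $r=1$, take $w=e_1+uf_1$. By induction it is enough to show that the kernel of one nonzero linear form contains a copy of $P_{r-1}(1)$ inside $P_r(1)$.

The form is a multiple of $B(x,\cdot)$ for a primitive vector $x$. After exchanging the $e_i$ with the $f_i$, if necessary, the $e$-part of $x$ is primitive. After a change of basis of the $e_i$, and the dual change of the $f_i$, we have $x=e_1+\sum\eta_if_i$. The vectors $e_i-\eta_if_1$ and $f_i$, for $i\geq2$, are orthogonal to $x$ and span a copy of $P_{r-1}(1)$. ∎

**Lemma 3.1.2.** *Suppose that the lattice $\Lambda\subset V_{\mathfrak p}$ has $P_{k+1}(1)$ as an orthogonal summand. Let $\dim U\leq k$, let $\delta=\pm1$, and let $u$ be a unit. Then some $g\in O(\Lambda)$ reverses $U$ and has $\det g=\delta$ and $\theta(g)=du$.*

**Proof.** By 3.1.1 there are $w,w'\in P_{k+1}(1)$ orthogonal to $U$, with $q(w)=u$ and $q(w')=1$. Both $-r_w$ and $-r_wr_{w'}$ lie in $O(\Lambda)$, reverse $U$, and have spinor norm $du$. Their determinants are opposite. ∎

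Over a finite field, a form in at least three variables is isotropic. Together with Hensel's lemma this gives:

**(3.1.3.)** *If $\mathfrak p$ is good and $m\geq 2r+1$, then $L_{\mathfrak p}=P_r(1)\perp N$ with $N$ unimodular.*

**Lemma 3.1.4.** *Let $n\geq6$ and let $\mathfrak p$ be good. There is a lattice $\Lambda\subset V_{\mathfrak p}$ such that, for all $x\in V_{\mathfrak p}$, $\delta=\pm1$ and $c\in F_{\mathfrak p}^\times$, some $g\in O(\Lambda)$ has $gx=-x$, $\det g=\delta$ and $\theta(g)=c$.*

**Proof.** Write $L_{\mathfrak p}=P_2(1)\perp N$, where $N$ is unimodular of rank $m-4\geq3$. Let $\varpi$ be a uniformizer. Replacing $e_1,e_2$ by $\varpi e_1,\varpi e_2$ gives a lattice $\Lambda=P_2(\varpi)\perp N$.

By 3.1.1, for any unit $u$ there are $w_1,w_2\in P_2(\varpi)\cap x^\perp$ with $q(w_1)=\varpi u$ and $q(w_2)=\varpi$. The module $N\cap x^\perp$ is a direct summand of $N$ of corank at most 1. Its reduction has more than half the dimension of $N/\mathfrak pN$, so it is not totally isotropic. Hence there is $w_3\in N\cap x^\perp$ with $q(w_3)$ a unit.

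For $e,f\in\{0,1\}$, the element $g=-r_{w_1}r_{w_2}^{\,e}r_{w_3}^{\,f}$ lies in $O(\Lambda)$ and sends $x$ to $-x$. Its spinor norm is $d\,\varpi^{1+e}u\,q(w_3)^f$. Choose $e$ to match the parity of the valuation of $c$. Then choose $f$ so that $\det g=\delta$, and finally $u$ so that $\theta(g)=c$. ∎

**3.2. Existence of backgrounds.**

**Proposition 3.2.1.**

*(a) If $n\geq6$, every form $q$ as in 1.1 has a 1-background.*

*(b) If $n\geq 4$ and $k<n/3$ is odd, the form (1.1.1) has a $k$-background.*

**Proof.** In both cases we take $K^0_{\mathfrak p}=O(\Lambda_{\mathfrak p})$ for suitable lattices $\Lambda_{\mathfrak p}$, almost all equal to $L_{\mathfrak p}$.

(a) Choose $b\in\mathcal O$ prime to $2d$ that has the same sign as $d$ at every real place. Put $a_0=db$, which is totally positive. We choose the lattices as follows.

- If $\mathfrak p$ is good and does not divide $b$, take $\Lambda_{\mathfrak p}=L_{\mathfrak p}$. It has the summand $P_2(1)$, by (3.1.3).
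- If $\mathfrak p$ divides $2d$, take any lattice with the summand $P_2(1)$. One exists because $m\geq7$ and every form over $F_{\mathfrak p}$ in at least five variables is isotropic.
- If $\mathfrak p$ divides $b$, then it is good, and we take the lattice of 3.1.4.

In the first two cases $b$ is a unit at $\mathfrak p$, and (3.0.1) follows from 3.1.2. In the third case it follows from 3.1.4.

(b) Here $d$ is a unit and we put $a_0=1$. By 3.1.2 it is enough to find, at each prime, a lattice with the summand $P_{k+1}(1)$. Note that $n\geq3k+1\geq2k+2$. Every odd prime is good, so by (3.1.3) we can take $L_{\mathfrak p}$ there.

The prime 2 is inert in $\mathbb Q(\sqrt5)$. Thus $F_2$ is a quadratic extension of $\mathbb Q_2$, and it splits Hamilton's quaternions. So the sum of four squares is an orthogonal sum of two hyperbolic planes over $F_2$. Since $k$ is odd, $2k+2$ is divisible by 4. Hence $x_1^2+\dots+x_{2k+2}^2$ is an orthogonal sum of $k+1$ hyperbolic planes over $F_2$, and the required lattice exists. ∎

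## Section 4. Small Local Groups.

We now construct the groups that remove the torsion and the short geodesics. Fix $q$ and a background $(K^0,a_0)$.

**4.1. Special primes.** We call $\mathfrak p$ *special* if:

1. it is good and does not divide $a_0$;
2. the elements $-1,a_0,c_1,\dots,c_m$ are squares in $F_{\mathfrak p}$;
3. it is generated by a totally positive element $\pi$.

The choice of $\pi$ is part of the data.

**Lemma 4.1.1.** *There are infinitely many special primes. Given a special prime $\mathfrak p_1=(\pi_1)$, there is another one, $\mathfrak p_2=(\pi_2)$, such that $\pi_1$ is a square in $F_{\mathfrak p_2}$ and $\pi_2$ is a square in $F_{\mathfrak p_1}$.*

**Proof.** Infinitely many primes split completely in any given finite extension of $F$. Let $F'$ be obtained from the narrow Hilbert class field by adjoining square roots of $-1,a_0,c_1,\dots,c_m$. All but finitely many primes that split completely in $F'$ are special.

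For the second statement, enlarge $F'$ by $\sqrt{\pi_1}$ and by the narrow ray class field modulo $\mathfrak p_1$. A prime that splits completely in this field has a totally positive generator $\pi_2\equiv1\pmod{\mathfrak p_1}$. Since $\mathfrak p_1$ is odd, $\pi_2$ is a square in $F_{\mathfrak p_1}$. ∎

**4.2. Three models.** Let $\mathfrak p=(\pi)$ be special. Over $F_{\mathfrak p}$ the form $q$ is a sum of $m$ squares. Since $-1$ is a square, the forms $x^2+y^2$, $xy$ and $\pi x^2+\pi y^2$ are all equivalent.

Each model below consists of a decomposition of $V_{\mathfrak p}$ into *blocks*, a norm, and a finite group $\Phi\subset O(V_{\mathfrak p})$. The norm is given by prescribing its values on a basis $(v_i)$ and setting $\|\sum t_iv_i\|=\max|t_i|\,\|v_i\|$. Norms of this kind go back to Goldman and Iwahori [GI].

**Model 0.** There is one block. The standard basis vectors have norm 1, and $\Phi=\{\pm1\}$.

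**Model 1** ($n$ even). Write $V_{\mathfrak p}=C\perp D$. The block $C$ has an orthogonal basis $v_1,v_2$ with $q(v_i)=\pi$ and $\|v_i\|=|\pi|^{1/2}$. The block $D$ has odd dimension $n-1$, and an orthogonal basis of vectors with $q=1$ and norm 1.

For $i=1,2$, let $\sigma_i$ act as $-1$ on $v_i$ and on $D$, and fix the other basis vector of $C$. Let
$$\Phi=\{1,\sigma_1,\sigma_2,\sigma_1\sigma_2\}.$$
The three involutions have $(-1)$-eigenspaces of dimensions $n,n,2$, and spinor norms $\pi,\pi,1$.

**Model 2** ($n\geq6$ even). Write $V_{\mathfrak p}=(X\oplus X^*)\perp C\perp D$. The blocks $C$ and $D$ are as in Model 1, except that $D$ now has odd dimension $n-5$. The blocks $X$ and $X^*$ are totally isotropic planes with bases $e_1,e_2$ and $f_1,f_2$, where
$$B(e_i,f_j)=\delta_{ij},\qquad\|e_i\|=|\pi|^{1/4},\qquad\|f_i\|=|\pi|^{-1/4}.$$
The group $\Phi$ is the quaternion group $\langle I,J\rangle$ of order 8. It acts on $X$ by
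$$I=\begin{pmatrix}\sqrt{-1}&0\\0&-\sqrt{-1}\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},$$
and on $X^*$ by the dual representation. It acts on $C\perp D$ through its abelian quotient, by $I\mapsto\sigma_1$ and $J\mapsto\sigma_2$.

The action on $X\oplus X^*$ factors through the perfect group $SL_2(F_{\mathfrak p})$, so it contributes nothing to determinants or spinor norms. The only involution in $\Phi$ is $I^2$, and its $(-1)$-eigenspace is $X\oplus X^*$, of dimension 4. Each element of order four has $\sqrt{-1}$ as an eigenvalue.

The following properties can be read off from the bases.

**(4.2.1.)** *In all three models $\Phi$ preserves the norm and each block. We have $|B(x,y)|\leq\|x\|\,\|y\|$. For each $s\neq0$ there is $y$ with $B(s,y)=1$ and $\|y\|=\|s\|^{-1}$.*

For the last statement, take a basis vector on which the norm of $s$ is attained, and let $y$ be a multiple of the unique basis vector that pairs nontrivially with it.

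**(4.2.2.)** *In Models 1 and 2 every element of $\Phi$ has determinant 1 and spinor norm $1$ or $\pi$. Each block is reversed by some element of $\Phi$. Nonzero vectors in different blocks have different norms.*

Indeed, $\sigma_1$ reverses $D$, $\sigma_1\sigma_2$ reverses $C$, and $I^2$ reverses $X$ and $X^*$. The nonzero norms on $D,X,C,X^*$ have the form $|\pi|^t$ with $t\equiv0,\frac14,\frac12,\frac34\pmod 1$, respectively.

In each model, using the operator norm, define
$$K^+=\{h\in SO(V_{\mathfrak p}):\|h-1\|<1\},\qquad K_{\mathfrak p}=\Phi\,K^+ .$$
The operator norm takes its nonzero values in $|\pi|^{\mathbb Z/4}$. The elements of $K^+$ preserve the norm, and $K^+$ is a compact open subgroup normalized by $\Phi$. So $K_{\mathfrak p}$ is a compact open subgroup of $O(V_{\mathfrak p})$. In Model 0 it consists of the elements of $O(L_{\mathfrak p})$ congruent to $\pm1$ modulo $\mathfrak p$.

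Let $p$ be the residue characteristic. If $h\in K^+$, then $h^{p^j}\to1$, so $h$ lies in a pro-$p$ subgroup. Since $p$ is odd, $h$ is a square in $K^+$. Thus $\theta$ is trivial on $K^+$.

**4.3. Negating vectors.**

**Lemma 4.3.1.** *In Models 1 and 2, for each $x\in V_{\mathfrak p}$ there is $g\in K_{\mathfrak p}$ with $gx=-x$, $\det g=1$ and $\theta(g)\in\{1,\pi\}$.*

**Proof.** Assume $x\neq0$. By (4.2.2), exactly one block component of $x$ has norm $\|x\|$, and the others have smaller norm. Let $\varphi\in\Phi$ reverse that block. Then $\|\varphi x+x\|<\|x\|$. Put
$$x_1=\varphi x,\qquad x_2=-x,\qquad s=x_1+x_2,\qquad t=x_2-x_1 .$$
We have $\|t\|<\|x\|$. Since $s=-2x-t$ and $|2|=1$, we have $\|s\|=\|x\|$. Also $B(s,t)=0$, because $q(x_1)=q(x_2)$.

Choose $y$ for $s$ as in (4.2.1), and define
$$A(v)=B(v,y)\,t-B(v,t)\,y .$$
Then $A$ is skew-adjoint, $As=t$, and $\|A\|\leq\|t\|/\|s\|<1$. Therefore the Cayley transform $h=(1-A)^{-1}(1+A)$ lies in $SO(V_{\mathfrak p})$. It lies in $K^+$ because $h-1=2(1-A)^{-1}A$.

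The equation $As=t$ can be rewritten as $(1+A)x_1=(1-A)x_2$, that is, $hx_1=x_2$. So $g=h\varphi$ sends $x$ to $-x$. It has determinant 1, and $\theta(g)=\theta(\varphi)\in\{1,\pi\}$. ∎

**4.4. Short elements.** We write $\chi_g$ for the characteristic polynomial of $g$.

**Lemma 4.4.1.** *In each model, if $g\in\varphi K^+$ with $\varphi\in\Phi$, then $\chi_g\equiv\chi_\varphi\pmod{\mathfrak p}$.*

**Proof.** We have $\|g\|=\|\varphi\|=1$ and $\|g-\varphi\|<1$. In the basis $(v_i)$ that defines the norm, the entries of an operator $T$ satisfy $|T_{ij}|\leq\|T\|\,\|v_j\|/\|v_i\|$. Up to sign, the coefficients of $\chi_T$ are sums of principal minors. In each monomial of a principal minor the factors $\|v_j\|/\|v_i\|$ multiply to 1. Hence corresponding monomials for $g$ and $\varphi$ are integral and differ by an element of absolute value less than 1. ∎

The *translation length* of $\gamma\in O^+$ is $\inf_z\operatorname{dist}(z,\gamma z)$. It is zero for elements of finite order.

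**Lemma 4.4.2.** *Let $R\geq0$. The following holds for all but finitely many special primes $\mathfrak p$. Let $K$ be any level whose group at $\mathfrak p$ is that of Model 0 or Model 1, and let $\gamma\in\Gamma(K)$ have translation length at most $2R$. Then:*

*(a) In Model 0, $\gamma=1$.*

*(b) In Model 1, either $\gamma=1$, or $\gamma$ is an involution whose $(-1)$-eigenspace has dimension $2$ or $n$.*

**Proof.** The element $\gamma$ lies in a compact group at every finite prime, so $\chi_\gamma$ has coefficients in $\mathcal O$. Its roots have absolute value at most $e^{2R}$. Under every other embedding of $F$ its roots have absolute value 1.

The monic polynomials of degree $m$ over $\mathcal O$ with these properties form a finite set $\mathcal P$, which depends only on $F$, $m$ and $R$. This set contains all the polynomials $(T+1)^e(T-1)^{m-e}$. Exclude the finitely many primes modulo which two different members of $\mathcal P$ are congruent.

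In Models 0 and 1 we have $\chi_\varphi\in\mathcal P$ for all $\varphi\in\Phi$. So 4.4.1 gives $\chi_\gamma=\chi_\varphi$ for some $\varphi\in\Phi$. A cocompact lattice has no parabolic elements, so $\gamma$ is semisimple. This gives (b). In Model 0 it gives $\gamma=\pm1$, and $-1\notin O^+$. ∎

## Section 5. Proof of the Main Theorem.

If $n\geq6$, let $q$ be any form as in 1.1. If $n=5$, let $q$ be the form (1.1.1). By 3.2.1 there is a 1-background $(K^0,a_0)$. We will find a level $K$ such that $\Gamma=\Gamma(K)$ has the following properties.

**(a)** Every element of $\Gamma$ has determinant 1.

**(b)** Every nontrivial element of $\Gamma$ has translation length greater than $2R$.

**(c)** $\Gamma$ reverses every positive line in $V$.

By (a) and (b), $M=\Gamma\backslash\mathbb H^n$ is then a closed orientable manifold with injectivity radius greater than $R$. By (c) and 1.3.1 it satisfies (i) and (iii). The Addendum follows as well, since $\Gamma$ is commensurable to $O(L)\cap O^+$ and $q$ is arbitrary when $n\geq6$.

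**First case: $n$ is odd.** Choose a special prime $\mathfrak p_1$ for which 4.4.2 holds. Let $K_{\mathfrak p_1}$ be the group of Model 0, and let $K_{\mathfrak p}=K^0_{\mathfrak p}$ at all other primes.

Each $\gamma\in\Gamma$ is congruent to $\pm1$ modulo $\mathfrak p_1$. Since $m$ is even and $\mathfrak p_1$ is odd, this gives (a). Property (b) is 4.4.2(a).

For (c) we apply 2.2.1 with $\delta=1$ and $a=a_0$. At $\mathfrak p_1$ take $g=-1$. It has determinant 1 and spinor norm $d$, and both $d$ and $a_0$ are squares in $F_{\mathfrak p_1}$. At the other primes use (3.0.1) with $u=1$.

**Second case: $n\geq6$ is even.** Choose a special prime $\mathfrak p_1=(\pi_1)$ for which 4.4.2 holds, and then $\mathfrak p_2=(\pi_2)$ as in 4.1.1. Let $K_{\mathfrak p_1}$ be the group of Model 1, let $K_{\mathfrak p_2}$ be the group of Model 2, and let $K_{\mathfrak p}=K^0_{\mathfrak p}$ at all other primes.

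Property (a) holds because $K_{\mathfrak p_1}\subset SO(V_{\mathfrak p_1})$.

To prove (b), suppose that $\gamma\neq1$ has translation length at most $2R$. By 4.4.2(b),
$$\chi_\gamma=(T+1)^e(T-1)^{m-e},\qquad e\in\{2,n\}.$$
By 4.4.1, $\chi_\gamma\equiv\chi_\varphi\pmod{\mathfrak p_2}$ for some $\varphi$ in the quaternion group. Since $\mathfrak p_2$ is odd, the residues of $1$, $-1$ and $\sqrt{-1}$ are distinct. So $\varphi$ does not have order four. If $\varphi=1$ then $e=0$, and if $\varphi=I^2$ then $e=4$. Both are impossible, because $n\geq6$.

To prove (c), let $U=Fx$ be a positive line. By 4.3.1, for $i=1,2$ there is $g_i\in K_{\mathfrak p_i}$ with
$$g_ix=-x,\qquad\det g_i=1,\qquad\theta(g_i)=\pi_i^{\epsilon_i},\quad\epsilon_i\in\{0,1\}.$$
Put $a=a_0\,\pi_1^{\epsilon_1}\pi_2^{\epsilon_2}$. This element is totally positive. We check the hypothesis of 2.2.1 with $\delta=1$.

- In $F_{\mathfrak p_1}$ both $a_0$ and $\pi_2$ are squares, so $\theta(g_1)=a$.
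- In $F_{\mathfrak p_2}$ both $a_0$ and $\pi_1$ are squares, so $\theta(g_2)=a$.
- At every other prime $a/a_0$ is a unit, and (3.0.1) provides the required element.

Hence $\Gamma$ reverses $U$. The Main Theorem and its Addendum are proved. ∎

## Section 6. Proof of Theorem A.

Let $q$ be the form (1.1.1), and let $k_0$ be the largest odd integer less than $n/3$. It exists because $n\geq4$. By 3.2.1(b) there is a $k_0$-background $(K^0,a_0)$. Choose a special prime $\mathfrak p_1$ for which 4.4.2 holds with $R=0$, and let $p$ be its residue characteristic. For $j\geq1$ define the level $K^{(j)}$ by
$$K^{(j)}_{\mathfrak p_1}=\{g\in O(L_{\mathfrak p_1}):g\equiv\pm1\pmod{\mathfrak p_1^{\,j}}\},\qquad K^{(j)}_{\mathfrak p}=K^0_{\mathfrak p}\quad(\mathfrak p\neq\mathfrak p_1).$$
Put $\Gamma_j=\Gamma(K^{(j)})$ and $M_j=\Gamma_j\backslash\mathbb H^n$.

By 4.4.2(a) the group $\Gamma_1$ is torsion-free. The group $K^{(j)}_{\mathfrak p_1}$ is normal in $K^{(1)}_{\mathfrak p_1}$, and the quotient is a finite $p$-group. So $M_j\to M_1$ is a regular cover of $p$-power degree. Moreover
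$$\bigcap_j\Gamma_j=\{\pm1\}\cap O^+=\{1\}.$$
The group $\Gamma_1$ has only finitely many conjugacy classes of translation length below any given bound, and the $\Gamma_j$ are normal in it. Hence the injectivity radius of $M_j$ tends to infinity.

Let $U\subset V$ be positive, of odd dimension $k\leq k_0$. Apply 2.2.1 with $\delta=(-1)^m$ and $a=a_0$, using $g=-1$ at $\mathfrak p_1$ and (3.0.1) elsewhere. We find that $U$ is reversed by an element of $\Gamma_j$ of determinant $(-1)^m$. By 1.3.1 we have $b_k(M_j)=0$. The case $k=1$ also gives (iii) of the Main Theorem.

If $n$ is even, the elements just found have determinant $-1$, so $M_j$ is not orientable. If $n$ is odd, every element of $\Gamma_j$ has determinant congruent to 1 modulo $\mathfrak p_1$, so $M_j$ is orientable. ∎
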